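\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\OO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
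\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}

\title{On the cone conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By combining algebraic, arithmetic and metric estimates for Wronskians, we prove the Morrison--Kawamata cone conjecture, for both the nef and the movable cone, for all complex klt Calabi--Yau pairs of dimension three. As a consequence, every smooth projective threefold has finitely many minimal models up to isomorphism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A surface of non-negative Kodaira dimension has one minimal model. A threefold can have many, connected by flops, and there can be infinite sequences of flops. One expects that such a sequence visits only finitely many isomorphism classes, so that its length is explained by birational automorphisms. For Calabi--Yau varieties, Morrison \cite{Mor93} and Kawamata \cite{Kaw97} expressed this expectation in terms of cones of divisors. Here is Totaro's version for pairs \cite{Tot10}.

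\begin{conjecture}\label{conj}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair with $K_X+\Delta\equiv0$.

(a) The group ${\rm Aut}(X,\Delta)$ has a rational polyhedral fundamental domain on the effective nef cone $\mathcal A^e(X)$, and finitely many orbits of faces given by contractions.

(b) The group ${\rm PsAut}(X,\Delta)$ has a rational polyhedral fundamental domain on the effective movable cone $\mathcal M^e(X)$, and finitely many orbits of chambers given by small $\Q$-factorial modifications (SQMs).
\end{conjecture}

Let us review what is known. The conjecture holds for surfaces \cite{Tot10} and abelian varieties \cite{PS12}, and its rational hull version holds for hyperk\"ahler manifolds \cite{Mar11,AV17}. In dimension three, Kawamata \cite{Kaw97} proved the finiteness statements over a base of positive dimension. F.~Xu proved the conjecture when $\kappa(X,-K_X)\ge\dim X-2$ \cite{Xu24}, for threefolds of positive augmented irregularity \cite{Xu25} (see also \cite{Gac25}), and for rationally connected threefold pairs \cite{Xu26}.

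These results leave out the case that motivated Morrison. We call $X$ a \emph{strict Calabi--Yau threefold} if it is smooth and projective, $K_X\sim0$, and $\pi_1(X)$ is finite. For such $X$ there are many examples, results in Picard number two \cite{LP13,Ogu14}, and deformation invariance \cite{Lut24}. Szendr\H oi \cite{Sze99} and Serebrennikov \cite{Ser26} showed that the minimal models carrying a polarisation of bounded degree are finite in number. What has been missing is a way to produce bounded divisors on an arbitrary minimal model.

We work over $\C$, and write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. A big class $\omega$ defines a norm on $N^1(X)$ by
$$\|M\|_\omega=\inf\{t>0\mid -t\omega\le M\le t\omega\}.$$
We say that $X$ \emph{has short classes} if there is a constant $C$ such that every $\omega$ of volume $1$ admits a Weil divisor $M\not\equiv0$ with $\|M\|_\omega\le C$. We begin with a reduction, see Section \ref{s:red}.

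\begin{theorem}\label{A}
If all strict Calabi--Yau threefolds have short classes, then Conjecture \ref{conj} holds in dimension three.
\end{theorem}

Consider a sequence of strict Calabi--Yau threefolds $X_i$ with bounded Euler numbers and ample $\Q$-divisors $\omega_i$ with $1\le\omega_i^3\le2$. We call it \emph{sparse} if the least $\omega_i$-norm of a nonzero integral class tends to infinity. We say that $(X,\omega)$ is \emph{$\ep$-uniform} if there are a birational morphism $\pi\colon Y\to X$ from a smooth projective variety and a $\Q$-divisor $E\ge0$ such that $\pi^*\omega-E$ is ample, with Seshadri constant greater than $\ep$ at every point. The next three theorems are proved in Sections \ref{s:alg}, \ref{s:ar} and \ref{s:an}.

\begin{theorem}\label{B}
A sparse sequence has a subsequence whose members are $\ep$-uniform for one $\ep>0$.
\end{theorem}

\begin{theorem}\label{C}
Fix a strict Calabi--Yau threefold $X$ and $\ep>0$. There is a constant $D$ with the following property. Let $X'$ be a minimal model of $X$ and $\omega$ an ample $\Q$-divisor on $X'$, with $1\le\omega^3\le2$ and $(X',\omega)$ $\ep$-uniform. Then the Ricci-flat metric of some ${\rm Aut}(\C)$-conjugate of $(X',\omega)$ has diameter at most $D$.
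\end{theorem}

\begin{theorem}\label{D}
Let $(X_i,\omega_i)$ be compact Ricci-flat K\"ahler threefolds with trivial canonical bundle, bounded diameter and $1\le\int\omega_i^3\le2$. Along a subsequence there are non-torsion classes $M_i\in H^2(X_i,\Z)$ for which the numbers $M_i^j\cdot\omega_i^{3-j}$ are bounded.
\end{theorem}

Together they give the main result, see Section \ref{s:end}.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds for every pair of dimension three.
\end{theorem}

\begin{corollary}\label{cor}
Every smooth complex projective threefold has only finitely many minimal models up to isomorphism.
\end{corollary}

\begin{remark}
In a sparse sequence, all effective $\Q$-divisors numerically equivalent to $\omega_i$ have tiny coefficients. Base loci then behave like curves, and Riemann--Roch gives lower bounds for numbers of sections. We use this to show that the curves of tiny degree form boundedly many contractible trees, which gives Theorem \ref{B}. On an $\ep$-uniform model one can take Wronskians repeatedly without creating base points. If all conjugates had large diameter, each repetition would lower the height of sections by a fixed amount, against the product formula. This gives Theorem \ref{C}. Finally, Theorem \ref{D} supplies a divisor that a sparse sequence cannot have.
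\end{remark}

\begin{remark}
Several ideas are borrowed. Differentiating sections comes from Ein--K\"uchle--Lazarsfeld \cite{EKL95}. The comparison of jets at a general point and along the diagonal, on a bundle over $X\times X$, comes from OpenAI's work on abundance; see \cite[\S7]{Jet26} for its Wronskian form. We apply it to a torsor obtained from the Serre construction. Theorem \ref{C} is an analogue of Masser's matrix lemma for abelian varieties. Its proof is in the spirit of Bost's slope method, and uses Ahlfors's treatment of the Pl\"ucker formulas and the growth of balls of sections \cite{BB10}. Section \ref{s:an} builds on Donaldson--Sun \cite{DS17} and Liu--Sz\'ekelyhidi \cite{LS21}. Holomorphic functions on noncollapsed K\"ahler limits are also the subject of the recent preprint \cite{Hol26}. We prove what we need and claim no priority for that section.

Section \ref{s:red} quotes the preprints \cite{Xu24,Xu25,Xu26,Ser26,Ope26}. The semiampleness theorem \cite{Ope26} enters only through Lemma \ref{eff}. Theorems \ref{B}--\ref{D} do not depend on these preprints.
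\end{remark}

\section{Preliminaries}

\subsection{Notations and conventions}
We write $P_\sigma+N_\sigma$ for the divisorial Zariski decomposition \cite{Nak04}. Multiples of $\Q$-divisors are large and divisible. When only leading terms matter, we suppress rounding. Given a polarisation $\omega$, we put $\mathcal F(m)=\mathcal F\otimes\OO(m\omega)$.

A strict Calabi--Yau threefold has $H^1(\OO_X)=H^2(\OO_X)=0$, and $\Omega_X$ is stable for every polarisation. Its minimal models are again strict, with the same Euler number \cite{Kol89}. Pseudo-effectivity is tested on movable curve classes \cite{BDPP13}. For these classes the maximal slope is additive in tensor products \cite{GKP16}, and the cotangent bundle of a projective manifold with trivial canonical class is semistable \cite{CP19}.

\subsection{Wronskians}
Let $L$ be a line bundle on a smooth threefold $Y$ and let $r=\binom{k+3}3$. The \emph{Wronskian of order $k$} of sections $s_1,\dots,s_r$ is
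$$W=\det(\partial^\alpha s_j/\alpha!)_{|\alpha|\le k,\ j\le r}\in H^0\bigl(Y,rL+\tfrac{rk}4K_Y\bigr).$$
The Wronskians vanish simultaneously exactly where $H^0(L)$ fails to generate $k$-jets. Expanding the determinant gives
\begin{equation}\label{ord}
\ord_xW\ge\sum_j\ord_xs_j-\sum_{|\alpha|\le k}|\alpha|.
\end{equation}

\subsection{Estimates for sections}
Let $X$ be a strict Calabi--Yau threefold, $\omega$ ample, and $Y\to X$ a projective morphism from a variety. A class on $Y$ is \emph{almost nef} if it is non-negative on all curves, except possibly those mapping onto one of finitely many curves of $X$.

\begin{lemma}\label{van}
(1) Let $\zeta$ be ample over $X$, with $\zeta-\delta\omega$ almost nef for some $\delta>0$. For a vector bundle $\mathcal F$ we have $H^j(Y,\mathcal F\otimes\OO(k\zeta))=0$ for $j\ge2$ and $k\gg0$. The same holds after reduction modulo a large prime.

(2) If $\zeta$ is almost nef, then $\vol(\zeta)\ge\zeta^{\dim Y}$.
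\end{lemma}

\begin{proof}
In (1), $\zeta$ is ample on the preimage of a general very ample surface $S\subset X$, and this persists under reduction. By Fujita vanishing on that preimage, $H^j(\mathcal F\otimes\OO(k\zeta))$ injects into $H^j(\mathcal F\otimes\OO(k\zeta+lS))$ for all $l\ge0$. The latter vanishes for $l\gg0$. For (2), add a small ample class and use $h^0\ge\chi$.
\end{proof}

\begin{lemma}\label{h0}
Uniformly in $k$, we have $h^0(S^k\Omega_X(m))\le\binom{k+2}2(m^3\omega^3/6+O(m^2))$. Given $\delta>0$, the same bound holds modulo a large prime, with $m+\delta k$ in place of $m$ on the right.
\end{lemma}

\begin{proof}
By Mehta--Ramanathan, $\Omega_X$ is semistable on the intersection $\Gamma$ of two general members of $|l\omega|$ for some $l$. Filter sections by their order along $\Gamma$. Per unit of rank, the $j$-th piece has dimension at most $(j+1)((m-jl)l^2\omega^3+1)$, and it vanishes if $jl>m$. Summing gives the bound. The twist of $T_X|_\Gamma$ by $\delta\omega$ is ample and stays ample modulo a large prime. So in that case $\mu_{\max}(S^k\Omega_X|_\Gamma)\le\delta k\,\omega\cdot\Gamma$, and the same sum applies.
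\end{proof}

On a smooth projective $n$-fold in characteristic $p$, let $\Fr$ be the $q$-th power Frobenius. The functor $\Fr^*$ is exact and multiplies $\ch_j$ by $q^j$. For a sheaf $\mathcal M$ with one-dimensional support cycle $[\mathcal M]$, Riemann--Roch gives
\begin{equation}\label{frob}
\chi(\Fr^*\mathcal M\otimes L)=q^n\bigl(\chi(\mathcal M)+\tfrac12K\cdot[\mathcal M]\bigr)+q^{n-1}\bigl(L-\tfrac12K\bigr)\cdot[\mathcal M].
\end{equation}
Locally an ideal $I$ has a reduction with $n$ generators. Hence $I^{(n+1)q}\subset I^{[q]}\subset I^q$ for $q\gg0$.

\section{Proof of Theorem \ref{A}}\label{s:red}

In this section $X$ is a projective $\Q$-factorial klt threefold with $K_X\equiv0$. Let $Y\to X$ be a $\Q$-factorial terminalisation of its index one cover, so that $K_Y\sim0$.

\begin{lemma}\label{eff}
Every rational pseudo-effective class $L$ on $X$ is effective.
\end{lemma}

\begin{proof}
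We may replace $X$ by $Y$. Run the $L$-MMP with scaling of an ample divisor $H$. Its steps exist because $L+tH$ is big for $t>0$. By \cite{Ope26}, a nef $\Q$-divisor on a projective klt variety with $K\equiv0$ is numerically semiample. So it suffices to exclude an infinite sequence of flops $Y_1\dashrightarrow Y_2\dashrightarrow\cdots$. We adapt the usual argument for threefold log flips.

The Cartier indices of Weil divisors on $Y_j$ are bounded in terms of the number $e$ of crepant divisors, which does not depend on $j$. For $e=0$ they equal $1$ by \cite[Lemma 5.1]{Kaw88}. In general, extract one crepant divisor $S$. By bend and break it contains a contracted curve $\Gamma$ with $0<-S\cdot\Gamma\le4$. This bounds the denominators of pullbacks, and we conclude by induction on $e$. So we may assume that $L$ is Cartier on every $Y_j$.

Let $\sigma_j(E)\ge0$ be the asymptotic multiplicity of $L$ on $Y_j$ along a divisorial valuation $E$. The $j$-th flop lowers it by a positive integer if the centre of $E$ is in the flopping locus, equivalently in the flopped locus. Otherwise it is unchanged. Choose $\Q$-factorial terminalisations $W_j\to Y_j$ that agree away from these loci. After dropping finitely many steps, $\sigma_j(S)=\sigma(S)$ is constant for all prime divisors $S$ on $W_1$.

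Each flop lowers some $E$ of discrepancy one: blow up a curve of $W_{j+1}$ over the flopped locus. Each $E$ is lowered finitely often. We show that only finitely many $E$ of discrepancy one are ever lowered.

The class $P_\sigma(L)$ on $W_1$ has asymptotic multiplicity at least $1$ along only finitely many curves. Indeed, on a resolution the ideals $\mathcal J(\|3P_\sigma+\delta H\|)$ stabilise as $\delta\to0$, by uniform global generation, and they vanish along these curves but along no divisor of $W_1$. So, with finitely many exceptions, $E$ is the blowup of a curve on $W_1$ of one of two kinds. Either $\sigma_1(E)<1$, and $E$ is never lowered. Or the curve lies on a component $S$ of $N_\sigma(L)$ and $\sigma_1(E)<\sigma(S)+1$; we call it an $S$-curve.

Argue by descending induction on $\sigma(S)$. For large $j$, every $E$ of discrepancy one lowered at step $j$ then has $\sigma_{j+1}(E)<\sigma(S)$. So $S\subset W_{j+1}$ contains no curve over the flopped locus. The induced maps between the normalisations of $S$ therefore extract no curves, and they contract each $S$-curve when it is first lowered. This happens finitely often.
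\end{proof}

\begin{proposition}\label{crit}
If $X$ has short classes, then Conjecture \ref{conj} holds for $X$.
\end{proposition}

\begin{proof}
Let $L$ be an extreme point of the convex hull of the big Weil divisor classes. There is no integral $M\not\equiv0$ with $L\pm M$ both big. Hence $\vol(L)$ is bounded, and the coefficients of $N_\sigma(L)$ are at most $1$.

Let $Z$ be the ample model of $L$, and $X'\to Z$ an SQM of $X$ on which $P=P_\sigma(L)$ is nef. Then $Z$ is a klt Calabi--Yau variety with an ample Weil divisor $L_Z$ of bounded volume. Such $Z$ are bounded \cite[Corollary 1.6]{Bir23}. Their Cartier indices are bounded \cite[Theorem 1.10]{HLQ23}, so a fixed multiple of $L_Z$ is very ample. By boundedness of Fano type fibrations \cite{Bir24}, applied to $X'\to Z$, there is a very ample $H$ on $X'$ with $H^3$ and $P\cdot H^2$ bounded.

In a projective family of finite type, the fibres isomorphic to $X$ in codimension one are covered by finitely many trivial families (\cite{Ser26}, in the form of \cite[Theorem 2.8]{Xu26}). So there are finitely many pairs $(X',[H])$ up to isomorphism, and finitely many $P$ up to ${\rm PsAut}(X)$. The divisor $N_\sigma(L)$ is contracted by $X'\to Z$, so each $P$ comes from finitely many $L$.

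Thus there are finitely many orbits of extreme points. By \cite[Proposition-Definition 4.1]{Loo14}, this implies that the rational hull of the big cone is covered by the translates of one rational polyhedral subcone. That subcone is effective by Lemma \ref{eff}. By \cite[Theorem 2.22 and \S3]{Xu24}, a rational polyhedral cone of effective classes whose translates cover $\mathcal M^e(X)$ gives all parts of the conjecture.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Consider the following property.
\begin{quote}
$(*)$ Every class of sufficiently large volume is $\ge M$ for some divisor $M$ with $h^0(M)\ge2$.
\end{quote}
It implies that there are short classes. It follows from Conjecture \ref{conj}(b): express the positive part in terms of generators of a fundamental domain, each of which has a moving multiple by threefold abundance. It also descends along surjective generically finite morphisms, by pushforward.

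We claim that $Y$ satisfies $(*)$. If $Y$ is strict, use the hypothesis and Proposition \ref{crit}. If $Y$ has positive augmented irregularity, use \cite[Theorem 6.5]{Xu25}. These two cases include all smooth $Y$. Otherwise $Y$ has a smoothing \cite{NS95}. Divisors extend to the smoothing because $H^2(\OO_Y)=0$, and flops deform \cite[Theorem 11.10]{KM92}. So a class that is ample on an SQM of $Y$ has the same volume on the very general fibre. Every big class dominates such a class of almost the same volume. Specialising effective divisors from the very general fibre now proves $(*)$.

Hence $X$ satisfies $(*)$, and Proposition \ref{crit} proves the conjecture when $\Delta=0$. Now take any threefold pair. If $\kappa(-K)\ge1$, apply \cite[Theorem 1.9]{Xu24}. If $\kappa(-K)=0$, the $\Delta$-MMP contracts only components of $\Delta$, and by abundance it ends with $\Delta=0$. Its steps preserve the movable cone conjecture by \cite[Theorem 1.3]{Xu24}, and the remaining statements follow from \cite[\S3]{Xu24}.
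\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:alg}

Fix a sparse sequence and drop the index $i$. Statements are meant for large $i$, and $c,C$ are positive constants independent of $i$. Let $1/\eta$ be the least norm of a nonzero integral class, so that $\eta\to0$. Then
\begin{equation}\label{coef}
\text{an effective $\Q$-divisor $D\le t\omega$ has coefficients at most $t\eta$.}
\end{equation}
We write $\ep(x)$ for the Seshadri constant of $\omega$ at $x$.

\subsection{Jets at a general point}
Let $B$ be $X$ or $X\times X$, polarised by $\omega_B=\omega$ or $p_1^*\omega+p_2^*\omega$. Let $P$ be either $B$ or a $\Ga$-torsor over an open subset of $B$ whose complement has codimension at least two. Put $n=\dim P$. The sheaf $\Omega_P$ descends to a reflexive sheaf $\mathcal V$ on $B$. In codimension one $\mathcal V$ is $\Omega_B$ or an extension of $\OO_B$ by $\Omega_B$, so it is semistable of slope zero for every movable class.

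Let $V_m\subset H^0(P,m\omega_B)$ be a graded algebra such that some $V_m$ generates $1$-jets at a general point. In the torsor case, assume that $V_m$ is $\Ga$-stable and has degree $O(m)$ on the fibres. The leading forms of sections at the generic point make a graded subspace $G_m\subset{\rm Sym}\,\mathcal V$ over $\C(B)$. We have $\dim G_m=\dim V_m$ and $G_mG_l\subset G_{m+l}$. Moreover $G_m$ is stable under partial derivatives, as one sees by differentiating with respect to $y$ a family of sections vanishing at $y$. For a tangent vector $u$ over $\overline{\C(B)}$, put
$$d(u)=\sup\{j/m\mid\partial_u^jG_m\ne0\},\qquad w=\sup\{\deg g/m\mid g\in G_m\}<\infty.$$

\begin{lemma}\label{gen}
Suppose $w\ge1$. There are $s\ge cw$ and a nonzero saturated subsheaf $N\subset\mathcal V$, preserved by all symmetries of the data, such that:

(1) $c_1(N)\equiv0$;

(2) if a space $H$ of tangent vectors meets $N^\perp$ trivially, then $G_m|_H$ contains all polynomials of degree at most $sm$.
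\end{lemma}

\begin{proof}
Let $F_s$ be the span of the vectors with $d(u)\le s$. It is defined over $\C(B)$, and it is a proper subspace if $s\le w/2n$. Fix a small $\delta=\delta(n)$. For some $s\in[\delta^nw/2n,w/2n]$ we have $F_s=F_{\delta s}$. Put $N=F_s^\perp$.

(1) Fix a movable class $\gamma$. Let $N/N'$ be the last Harder--Narasimhan quotient of $N$, of slope $-a$. Then $0\le-\deg N\le na$, $\mu_{\max}(N')\le0$ and $\mu_{\max}(\mathcal V/N)\le na$. Choose $u\in N'^\perp\setminus N^\perp$ and $g\in G_m$ of degree greater than $sm$ in the direction $u$. Replacing $g$ by a power, we may assume $\dim G_{2m}\le2^{n+1}\dim G_m$.

The bundle $V_{2m}\otimes\OO_P$ descends to a sheaf of degree zero. Filter it by vanishing order, then by the degree $q+r$ of leading forms modulo $N'$, then by the degree $r$ modulo $N$. The graded pieces embed in
$$S^pN'\otimes S^q(N/N')\otimes S^r(\mathcal V/N)\otimes\OO(2m\omega_B).$$
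Their slopes are thus at most $2m\omega_B\cdot\gamma-(q+r)a+(n+1)ra$. We always have $r\le2n\delta sm$, since $N^\perp=F_{\delta s}$. Since $gG_m\subset G_{2m}$, the pieces with $q+r\ge sm$ make up at least the fraction $2^{-n-1}$ of the rank. Therefore
$$0\le2\omega_B\cdot\gamma-2^{-n-1}sa+2n(n+1)\delta sa.$$
For small $\delta$ this gives $a\le C\omega_B\cdot\gamma$. As $\gamma$ is arbitrary, $0\le-c_1(N)\le C\omega_B$. Since $N^1(X\times X)=N^1(X)^2$, sparseness gives $c_1(N)\equiv0$.

(2) For each nonzero $u\in H$, differentiation produces a form in some $G_m$, of degree greater than $sm$, that is nonzero at $u$. Taking powers and derivatives of finitely many of them, we find $k_0>sm_0$ such that the forms of degree $k_0$ in $G_{m_0}$ have no common zero on $H\setminus0$. The polynomial ring of $H$ is finite over the algebra they generate, and its module generators come from some $G_{m_1}$. This proves (2) for large $m$.
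\end{proof}

\begin{corollary}\label{thick}
There is a rational constant $\ep_0\in(0,1)$ with $\ep(x)>\ep_0$ at a general point. Effective $\Q$-divisors $D\equiv\omega$ have multiplicity at most $C$ at a very general point.
\end{corollary}

\begin{proof}
Take $P=X$ and the full section ring. Counting dimensions gives $w\ge1$. Stability gives $N=\Omega_X$. So $sm$-jets are generated, and $cw\le s\le2^{1/3}$.
\end{proof}

\subsection{Jets at special points}
Let $\ep\le\ep_0$ be rational. A \emph{Wronskian divisor of level $\ep$} is a divisor $\frac1{rm}{\rm div}\,W\equiv\omega$, where $W\ne0$ is a Wronskian of order $k=\ep m$ of sections of $m\omega$. For divisible $m$ their base locus is a fixed closed set $\Sigma_\ep$, and
$$\{\ep(x)<\ep\}\subset\Sigma_\ep\subset\{\ep(x)\le\ep\}.$$

\begin{lemma}\label{wr}
If $\ep(x)<\ep/5$, then every Wronskian divisor of level $\ep$ has multiplicity at least $c\ep$ at $x$.
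\end{lemma}

\begin{proof}
Suppose $\ord_xW\le\delta rk$ with $\delta$ small. We may assume that $s_1,\dots,s_r$ have independent leading forms at $x$. By \eqref{ord}, for some $j\in[k/3,k/2]$ the leading forms of degree $j$ span a subspace of codimension at most $C\delta j^2$. Its base multiplicities on $\PP^2$ are at most $C\sqrt\delta j$.

Blow up $x$, with exceptional divisor $E$. Let $\Delta$ be $20/j$ times the average of the strict transforms of many general members of $|m\omega|$ having multiplicity $j$ at $x$. Near $E$ its multiplicities are less than $1$, so the pair is klt there. Also $K+\Delta\equiv(20m/j)\omega-18E$.

By the cone theorem \cite[Theorem 1.1]{Fuj11}, the cone of curves is generated by its $(K+\Delta)$-non-negative part, classes from the non-lc locus, and curves $\Gamma$ with $-6\le(K+\Delta)\cdot\Gamma<0$. Classes of the second kind have degree zero on $E$, and curves of the third kind have $E\cdot\Gamma\ge1$. So $(20m/j)\omega-12E$ is nef, and $\ep(x)\ge\ep/5$.
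\end{proof}

By Lemma \ref{wr} and \eqref{coef}, the set $\Sigma^+=\Sigma_{\ep_0/6}$ has dimension at most one.

\begin{lemma}\label{diff}
There is a constant $A$ with the following properties.

(1) For a finite map $\nu\colon\Gamma\to X$ from a smooth curve with image not in $\Sigma^+$, the Harder--Narasimhan slopes of $\nu^*\Omega_X$ have absolute value at most $A\,\omega\cdot\Gamma$.

(2) Let $I$ be an ideal with cosupport of dimension at most one, and $E$ the exceptional divisor of its blowup. Let $D\le2\omega$ be an effective $\Q$-divisor such that $lD$ is defined by a section of $I^{tl}$, with $t\ge2\eta$. Then $D+2A\eta\omega-(t-2\eta)E$ is almost nef.

(3) If $\ep\le c$ and $\ep(x)<c\ep$, then $x$ lies on a curve of degree at most $\ep$.
\end{lemma}

\begin{proof}
(1) Let $\nu^*\Omega_X\to Q$ be a quotient line bundle with kernel $K$. Give $Q$ weight one and $K$ weight two. The jets of $m\omega$ of weight at most $k=\ep_0m/6$ form a quotient of the bundle of $k$-jets on $\Gamma$. It is generically globally generated, and filtered by the bundles $Q^a\otimes S^bK(m)$ with $a+2b\le k$. Its slope is $m\omega\cdot\Gamma+(k/8+o(k))\deg Q$. So $\deg Q\ge-C\omega\cdot\Gamma$. This holds on all finite covers of $\Gamma$, and $\deg\nu^*\Omega_X=0$, so (1) follows.

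(2) By \eqref{coef}, all but finitely many curves $\Gamma$ have $a=\mult_\Gamma D\le2\eta$. The derivatives of order $al$ of the equation of $lD$ give a nonzero section of $S^{al}\Omega_X\otimes\OO(lD)$ on the normalisation of $\Gamma$. It vanishes along $I^{(t-a)l}$. By (1), $(t-a)E\cdot\Gamma\le(D+aA\omega)\cdot\Gamma$.

(3) By Lemma \ref{wr}, a curve $\Gamma\not\subset\Sigma_\ep$ through $x$ has $\omega\cdot\Gamma\ge c\ep\mult_x\Gamma$. So $\ep(x)$ is computed by a component $\Gamma$ of $\Sigma_\ep$. A general $y\in\Gamma$ has $\ep(y)\le\ep$. The same argument at level $\ep_0/6$ shows that $\ep(y)$ is computed by a component of $\Sigma^+$, necessarily $\Gamma$. Thus $\omega\cdot\Gamma\le\ep$.
\end{proof}

\subsection{Null curves are rational}
A \emph{null curve} is a reduced curve $\Sigma\subset X$, given along a subsequence, with $\omega\cdot\Sigma\to0$. A \emph{thickening} is a subscheme $Z$ whose support is a null curve $\Sigma$, with $I_Z\supset I_\Sigma^l$ for some $l$ independent of $i$. Then $\omega\cdot Z\to0$. Constants do not depend on $Z$, although the meaning of ``large $i$'' may. Put
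$$T(Z)=\sup\{t\mid H^0(I_Z^{tm}(m))\ne0\text{ for some }m\}.$$

\begin{lemma}\label{F}
Let $Z$ be a thickening and $T=T(Z)$. Then $\omega-\frac T2E$ is almost nef on the blowup of $Z$, and
$$T^3\chi(\OO_Z)+10T^2\,\omega\cdot Z\ge1/48.$$
\end{lemma}

\begin{proof}
Lemma \ref{wr} and the inclusion $I_\Sigma^{(2j)}\subset I_\Sigma^j$ \cite{ELS01} give $T\ge c/l$. Since $\eta\to0$, the first statement follows from Lemma \ref{diff}(2).

The class $\omega-2TE$ is negative on a covering family of curves. So it is still not pseudo-effective modulo a large prime $p$. Let $q$ be a large power of $p$, and put $m=10q/T$ and $m'=q/2T$. Lemma \ref{van} gives $H^2(I_Z^{4q}(m))=0$. Hence $H^1(\OO/I_Z^{4q}(m))=0$, and so $H^1(\Fr^*\OO_Z(m))=0$. On the other hand $H^0(I_Z^q(m'))=0$. Using \eqref{frob},
$$h^0(\OO_X(m'))\le h^0(\Fr^*\OO_Z(m'))\le h^0(\Fr^*\OO_Z(m))=q^3\chi(\OO_Z)+q^2m\,\omega\cdot Z.$$
Let $q\to\infty$.
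\end{proof}

\begin{proposition}\label{K}
Every thickening has $H^1(\OO_Z)=0$.
\end{proposition}

\begin{proof}
Suppose that the dualising sheaf of $Z$ has a nonzero section. Replace $Z$ by the scheme defined by its annihilator. Then $Z$ is Cohen--Macaulay, and $\OO_Z$ embeds in the dualising sheaf with finite cokernel. So $\chi(\OO_Z)\le0$, and $T(Z)\to\infty$ by Lemma \ref{F}. Choose integers $t\to\infty$ with $t<T(Z)/2$ and $t^2\omega\cdot Z\le1/2$.

\smallskip
\noindent\textbf{Step 1.} We construct a torsor with many sections.

Since $H^2(\OO_X)=0$, the Serre construction \cite{Har80} gives an extension
$$0\to\OO_X\to\mathcal G\to I_Z\to0$$
with $\mathcal G$ reflexive. Its local splittings form a $\Ga$-torsor $Q$ over $U=X\setminus Z$. This torsor is nontrivial, since otherwise $\mathcal G$ would be $\OO_X^2$ with split extension.

Let $k=tm$ and $\mathcal G_k=(S^k\mathcal G)^{**}$. Then $\ch_2(\mathcal G_k)=-\binom{k+2}3[Z]$. Since $\mathcal G_k$ is self-dual, $2\ch_3(\mathcal G_k)$ is the length of $\mathcal Ext^1(\mathcal G_k,\OO_X)$, so it is non-negative. On a general very ample surface $S$, the twist of $\mathcal G|_S$ by $\omega/t$ is ample. Indeed, the blowup of $Z\cap S$ is a tautological divisor in $\PP(\mathcal G|_S)$, and Lemma \ref{F} applies to the curves inside it. As in Lemma \ref{van}, we get $H^2(\mathcal G_k(m))=0$. By Riemann--Roch, $F_m=H^0(\mathcal G_k(m))$ has dimension at least $ctm^4$.

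The space $F_m$ consists of the sections of $m\omega$ on $Q$ of degree at most $k$ on the fibres. Put
$$P=(Q\times Q)/\Ga\longrightarrow U\times U,\qquad V_m=(F_m\otimes F_m)^{\Ga},$$
for the diagonal action. Let $a_j\le k+1$ be the sizes of the Jordan blocks of $\Ga$ on $F_m$. Then
$$\dim V_m=\sum_{j,l}\min(a_j,a_l)\ge\frac{(\dim F_m)^2}{k+1}\ge ctm^7.$$
So the number $w$ attached to $V_\bullet$ tends to infinity.

\smallskip
\noindent\textbf{Step 2.} We show $\dim V_m\ge cw^6m^7$.

By its dimension, $V_m$ has an element of degree at least $m$ on the fibres. Being $\Ga$-stable, it induces all polynomials of degree at most $m$ on a general fibre. It also contains $H^0(m\omega)^{\otimes2}$. So by Corollary \ref{thick}, $V_{2m}$ generates $\ep_0m$-jets at a general point.

Let $N$ be given by Lemma \ref{gen}. Suppose $N\cap\Omega_B=0$. Then $N$ splits $\mathcal V\to\OO$, and restriction to $U\times\{x\}$ gives a connection on $Q$. Its curvature lies in $H^0(U,\Omega^2)=0$. So the class of $Q$ comes from $H^1_{\rm dR}(U)=0$, a contradiction. Hence $N\cap\Omega_B$ is a nonzero subsheaf of degree zero. By stability of $\Omega_X$ and symmetry in the two factors, it has rank six.

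Thus some hyperplane $H=\{y=0\}$ meets $N^\perp$ trivially. Lift the polynomials of Lemma \ref{gen}(2) and multiply them by $y^j$ for $j\le\ep_0m$. The products are independent, which proves the claim.

\smallskip
\noindent\textbf{Step 3.} We compare with the diagonal.

The diagonal of $Q$ gives a copy $\Delta$ of $U$ in $P$. Its conormal bundle is an extension of $\OO_U$ by $\Omega_U$. By Lemma \ref{h0}, vanishing to order $j$ along $\Delta$ imposes at most $Cj^4m^3$ conditions on $V_m$. So $V_m$ has a basis $s_1,\dots,s_r$ of which half vanish along $\Delta$ to order at least $cw^{3/2}m$.

Let $e\le rmw$ be the sum of the degrees of a homogeneous basis of $G_m$. The determinants $\det(\partial^{\alpha_l}s_j)$ vanish identically when $\sum|\alpha_l|<e$. Those with $\sum|\alpha_l|=e$ are therefore the components of a nonzero section of a sum of copies of $\Omega_P^{\otimes e}\otimes\OO(rm\omega_B)$. This section is $\Ga$-invariant, so it descends to $U\times U$. As in \eqref{ord}, it vanishes along the diagonal to order at least
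$$\nu=rm(cw^{3/2}-w).$$

Restrict it to $U\times\{x\}$ for very general $x$, and take the first nonzero graded piece. We get a nonzero section of $\Omega_X^{\otimes e'}(rm)$, with $e'\le e$, of order at least $\nu$ at $x$. By Lemma \ref{diff}(1), the class $(rm+Ae)\omega-\nu E$ on the blowup of $x$ is non-negative on movable curves, hence pseudo-effective. Corollary \ref{thick} gives $w^{3/2}\le Cw$, contradicting $w\to\infty$.
\end{proof}

So a null curve is a forest of smooth rational curves. At each singular point it is formally a union of two or three coordinate axes.

\subsection{Bounds for null curves}
Let $\PP=\PP(\Omega_X)$, with tautological class $\xi$. Then $K_\PP=-3\xi$, and $\xi+A\omega$ is almost nef. So $0\le(\xi+A\omega)^4\cdot\omega=6A^2\omega^3-c_2\cdot\omega$. Since $c_3$ is bounded, for $b\ge1$ we have
\begin{equation}\label{top}
(\xi+b\omega)^5=10b^3\omega^3-5b\,c_2\cdot\omega-c_3\ge10b^3\omega^3-Cb.
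\end{equation}

\begin{lemma}\label{G}
Let $n,N$ be positive integers independent of $i$. Suppose we are given:

(a) a thickening $Z$ with $\chi(\OO_Z)\le nN$;

(b) an ideal $\mathfrak b\supset I_Z\OO_\PP$ with one-dimensional cosupport, such that $\mathfrak b\otimes\OO(n\xi)$ is globally generated over $X$;

(c) a quotient $\mathcal M$ of $(\OO_\PP/\mathfrak b)^n$ with $\xi\cdot[\mathcal M]\le-N$, $\chi(\mathcal M)\le nN$ and $\omega\cdot[\mathcal M]\to0$.

Then $N$ is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Here constants may depend on $n$. Put $b=A+1+2/T(Z)$. Lemma \ref{F} gives $b\le CN^{1/3}$. It also shows that $\xi+b\omega-aE$ satisfies the hypotheses of Lemma \ref{van}(1) on the blowup of $\mathfrak b$, for $0<a<1/n$.

Reduce modulo a large prime $p$. Let $q$ be a large power of $p$, $k=(7n+3)q$, and $L=k(\xi+b\omega)$. Then $H^2(\mathfrak b^{6q}\otimes L)=0$, so $H^1(L)^n$ surjects onto $H^1(\Fr^*\mathcal M\otimes L)$. By \eqref{frob}, the latter has dimension at least $Nq^5$. By Lemma \ref{van}, $h^1(L)=h^0(L)-\chi(L)$. Lemma \ref{h0} with $\delta=1/b$ and \eqref{top} bound this by $Cbq^5$. Hence $N\le CN^{1/3}$.
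\end{proof}

\begin{lemma}\label{bound}
(1) After passing to a subsequence, there is a constant $\ep>0$ such that $\Sigma=\Sigma_\ep$ is empty or a null curve with boundedly many components.

(2) An irreducible null curve $\Gamma$ has $T(\Gamma)\le C$.
\end{lemma}

\begin{proof}
The tangent directions of a smooth rational curve $\Gamma$ lift it to $\tilde\Gamma\subset\PP$, with $\xi\cdot\tilde\Gamma=-2$.

(1) For a null curve with $N$ components the lifts are disjoint. Apply Lemma \ref{G} with $n=3$ to the structure sheaf of their union. It bounds $N$. So boundedly many curves have degree at most some $c$. After passing to a subsequence, each of their degrees tends to zero or stays away from zero. Now use Lemma \ref{diff}(3).

(2) On the blowup of $\tilde\Gamma$, the class $\zeta=\xi+b\omega-E/2$ is almost nef for some $b\le C$, by Lemma \ref{F}. The normal bundle of $\tilde\Gamma$ has degree $-8$. Hence $\zeta^5\ge-C$ and
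$$\zeta^4\cdot E=\tfrac12(\xi+b\omega)\cdot\tilde\Gamma+\tfrac1{16}E^5\le-\tfrac13.$$
Let $\theta$ be the nef class obtained by resolving the system of Wronskian divisors of level $\ep_0/6$. Let $a$ be the multiplicity of a general member along $\Gamma$. The system has no fixed component, so $\theta$ pushes forward to $\omega-aE$. Thus $\zeta^4\cdot\theta\ge a/3$. Intersecting general members shows $\zeta^3\cdot\theta^2\ge0$ and $\zeta^2\cdot\theta^3\ge0$. By Lemmas \ref{van}(2) and \ref{h0},
$$5a/3-C\le(\zeta+\theta)^5\le\vol(\xi+(b+1)\omega)\le C.$$
So $a\le C$.

By concavity of $\vol^{1/3}$, the sections of $m\omega$ of order at least $\lambda T(\Gamma)m$ along $\Gamma$ have codimension at most $(3\lambda+o(1))h^0(m\omega)$. For a small constant $\lambda$ this is less than $r/2$. Then \eqref{ord} gives $a\ge\lambda T(\Gamma)/2-1$.
\end{proof}

\subsection{Contracting the null curves}
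Keep $\Sigma$ and $\ep$ as in Lemma \ref{bound}(1), and write $I=I_\Sigma$.

\begin{proposition}\label{contr}
After passing to a subsequence, there are a constant $l$ and ideals $\mathfrak a$ with $I^l\subset\mathfrak a\subset I$, such that the blowup of $\mathfrak a$ is smooth and $-E$ is very ample on its reduced exceptional divisor.
\end{proposition}

\begin{proof}
We may treat each connected component of $\Sigma$ separately, so assume $\Sigma$ connected. Proposition \ref{K} gives $H^1(I/I^2)=0$, and the Hilbert polynomial of $I/I^2$ is bounded because $K_X\sim0$. So for each $l$ the schemes $V(I^l)$ form a bounded family. Take their ultraproducts for a nonprincipal ultrafilter. These are projective schemes over an algebraically closed field $\K$ of characteristic zero. They fit together to a smooth formal threefold $\fX$ with trivial canonical bundle, whose underlying curve we still call $\Sigma$.

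A coherent sheaf on $\fX$ or $\PP(\Omega_\fX)$ that is killed by a power of $I$ comes from a sequence of sheaves with the same numerical invariants. So the preceding lemmas apply to it. On $\fX$, coherent sheaves have $H^2=0$, and $H^1(\OO_\fX)=0$. Hence globally generated sheaves have $H^1=0$. The local rings of $\fX$ are excellent, so formal surfaces in it can be normalised and resolved. Let $R=H^0(\OO_\fX)$, with maximal ideal $\mathfrak m$.

\smallskip
\noindent\textbf{Step 1.} For each component $\Gamma$ of $\Sigma$ and each $\lambda\ge1$,
\begin{equation}\label{cubic}
\dim R/(R\cap I_\Gamma^\lambda)\ge c\lambda^3.
\end{equation}

By the Mittag-Leffler condition, $R$ and $H^0(\OO/I^l)$ have the same image in $\OO/I_\Gamma^\lambda$ for some $l$. Let $Z\subset V(I^l)$ be cut out by the sections mapping to zero. Its ideal in $V(I^l)$ is globally generated, so $\chi(\OO_Z)$ is the left side of \eqref{cubic}. We have $T(Z)\le T(\Gamma)/\lambda\le C/\lambda$ by Lemma \ref{bound}(2). Now apply Lemma \ref{F}.

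\smallskip
\noindent\textbf{Step 2.} Let $\fS\subset\fX$ be a reduced formal surface with connected normalisation, and $\nu\colon\fS'\to\fS$ a resolution. We claim that the curves of $\Sigma'=\nu^{-1}\Sigma$ have negative definite intersection matrix.

Suppose not. Then $\fS$ contains a component $\Gamma$ of $\Sigma$. We have $H^1(\OO_\fS)=0$, the sheaf $\nu_*\OO/\OO$ has support of dimension at most one, and $R^1\nu_*\OO$ has finite length. So $H^1(\OO_{\fS'})$ is finite dimensional. By Riemann--Roch, no effective divisor supported on $\Sigma'$ has positive square. Hence the matrix is negative semidefinite, and its kernel is spanned by an effective divisor $F$ with full support.

Assume first that $H^0(\OO_{\fS'})=\K$. Then $K_{\fS'}\cdot F\ge0$. Otherwise we could contract $(-1)$-curves until $F$ is a smooth rational curve of square zero, whose formal neighbourhood has nonconstant functions. By adjunction, $\nu^*\OO(\fS)\cdot F\ge0$. So every nonzero section of $\nu^*\OO(-j\fS)$ has its divisor supported on $\Sigma'$. The ratio of two such sections has divisor proportional to $F$, so it or its inverse is regular, hence constant. Thus $h^0(\nu^*\OO(-j\fS))\le1$, and $\dim R/(R\cap I_\fS^\lambda)\le\lambda$. This contradicts \eqref{cubic}.

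So there is a nonzero function $t$ on $\fS'$ vanishing on $\Sigma'$. Its divisor has degree zero on $F$, so it is supported on $\Sigma'$. Thus $\fS'$ is the completion of a projective surface over $\K[[t]]$. The generic fibre has genus zero, because $H^1(\OO_{\fS'})$ is finite dimensional. After blowing up points, the tangent directions of the fibres define $\tilde\nu\colon\fS'\to\PP(\Omega_\fX)$, and $\xi$ has degree at most $-2$ on the fibres.

Let $\mathcal M_\infty$ be a twist of $\tilde\nu_*\OO$ by a line bundle so ample that it is globally generated. For $N\ge1$, let $Z$ be the image of $V(t^N)$ in $\fX$, and put
$$\mathcal M=\mathcal M_\infty/t^N\mathcal M_\infty,\qquad\mathfrak b={\rm Ann}(\mathcal M_\infty)+I_Z\OO_\PP.$$
The numbers $\chi(\mathcal M)$ and $\xi\cdot[\mathcal M]\le-2N$ are proportional to $N$, and $\chi(\OO_Z)\le h^0(\OO_{\fS'}/t^N)=O(N)$. So the hypotheses of Lemma \ref{G} hold with $n$ independent of $N$. This is impossible for large $N$.

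\smallskip
\noindent\textbf{Step 3.} We contract $\Sigma$.

The ideal $J=\mathfrak m\OO_\fX$ is nonzero and globally generated, so $H^0(\OO/J)=\K$. Suppose that $V(J)$ contains a surface $\fS$. Then $\OO/J$ contains a coherent $\OO_\fS$-module with full support. By Step 2, the negative of some effective divisor supported on $\Sigma'$ is ample. So every nonzero torsion-free coherent sheaf on $\fS'$ has infinitely many independent sections. Multiplying by the conductor, we get the same on $\fS$. Torsion sheaves on $\fS$ have finite dimensional $H^1$, so this holds for every module with full support, a contradiction. Also, $\OO/J$ has no nonzero subsheaf supported at a closed point, since this would give a nonconstant section. Hence $J$ contains a power of $I$.

Generators of $J$ taken from $\mathfrak m$ now define a proper adic morphism to a formal affine space. By Grothendieck's existence theorem, $\fX$ is the completion of a projective scheme $\mathcal X$ over the Noetherian ring $R$. By \eqref{cubic}, $\dim R=3$, so $\mathcal X\to{\rm Spec}\,R$ is birational. An exceptional divisor would be fibred over a curve, contradicting Step 2. So the map is an isomorphism away from the closed point.

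Choose an $\mathfrak m$-primary ideal whose blowup is regular and dominates $\mathcal X$. A power of it generates an ideal $\mathfrak a\subset\OO_\fX$ with the required properties. Since $\mathfrak a$ contains a power of $I$, it comes from ideals on the $X_i$. In \'etale coordinates in which $\Sigma$ is a union of axes, these form a bounded family of ideals on $\mathbb A^3$. Their blowups therefore have the same properties for almost all $i$ in the sense of the ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $\Sigma$ is empty, take $Y=X$. Otherwise let $Y$ be the blowup of $\mathfrak a$. The Wronskian divisors of level $\ep$ have base locus $\Sigma$. By Lemma \ref{wr} and \cite{ELS01}, their pullbacks contain $2tE$ for a rational constant $t>0$. So $\omega-2tE$ is nef.

Put $\theta=\omega-tE$, and let $y$ be a point of a curve $\Gamma\subset Y$. If $\Gamma\subset E$, very ampleness gives $\theta\cdot\Gamma\ge t\mult_y\Gamma$. If $y\in E$ and $\Gamma\not\subset E$, then $\theta\cdot\Gamma\ge tE\cdot\Gamma\ge t\mult_y\Gamma$. If $y\notin E$, then $\theta\cdot\Gamma\ge\omega\cdot\Gamma/2\ge(\ep/2)\mult_y\Gamma$. So $\theta$ is ample by Seshadri's criterion, with uniformly positive Seshadri constants.
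\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:ar}

We may assume that $\ep<1$ is rational. All Wronskians in this section have order $k=\ep m$. A holomorphic volume form $\varpi$ identifies them with sections of $rm\omega$.

\subsection{Wronskians on manifolds of large diameter}

\begin{lemma}\label{gain}
Let $(X,\omega)$ be a polarised Calabi--Yau threefold with $1\le\omega^3\le2$ and $\int|\varpi|^2\ge\kappa>0$. Give $m\omega$ the powers of a hermitian metric whose curvature is the Ricci-flat metric, and let $D$ be its diameter. If $D\ge D_0(\ep,\kappa)$, then for all large $m$ and all $s_j\in H^0(m\omega)$,
$$\sup|W(s_1,\dots,s_r)|\le e^{-rmD/4}\prod_j\sup|s_j|.$$
\end{lemma}

\begin{proof}
Let $\mu$ be the Riemannian probability measure, which is proportional to $|\varpi|^2$. We may assume that $\sup|s_j|=1$ and $W\ne0$. Fix a ball $B=B(x,1)$. Bishop--Gromov gives $\mu(B)\ge D^{-6}$. Constants depend only on $\ep$ and $\kappa$.

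\smallskip
\noindent\textbf{Step 1.} We prove an estimate valid for any hermitian product $h$ on $H^0(m\omega)$.

Let $|W_j|^2$ be the sum of the squared norms of the Wronskians of order $j$ formed from an orthonormal basis. Put $r_j=\binom{j+3}3$. Work on the open set where $k$-jets are generated, in coordinates with $\varpi=dz_1dz_2dz_3$.

The sections of order $j$ at a point, modulo those of higher order, form the space $S^j$ of forms of degree $j$. It inherits a metric $h_j$. Define $a_j$ by requiring that $e^{a_j}h_j$ have the same determinant as the Fock metric, for which the monomials are orthogonal and $|z^\alpha|^2=\alpha!$. Then
\begin{equation}\label{sum}
\log|W_k|^2=\sum_{|\alpha|\le k}(a_{|\alpha|}-\log\alpha!).
\end{equation}

For $j<k$, let $g_j$ be the pullback of the Fubini--Study form by the Wronskians of order $j$. The usual formula for the differential of a map to a Grassmannian says that $g_j(u,\bar u)$ is the squared Hilbert--Schmidt norm of $\partial_u\colon(S^{j+1},h_{j+1})\to(S^j,h_j)$. For the Fock metrics, both $\sum\partial_l^*\partial_l$ and $\sum\partial_l\partial_l^*$ are scalar. By the Kempf--Ness theorem, these metrics minimise $\sum\|\partial_l\|^2$ among metrics with the same determinants. The minimum is $3r_j$. So ${\rm tr}\,g_j\ge3r_je^{a_{j+1}-a_j}$ in every unimodular frame, which gives
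$$\det g_j\ge r_j^3e^{3(a_{j+1}-a_j)}.$$
Since $\int g_j^3\le C(r_jm)^3$, Jensen's inequality yields $\fint_B(a_{j+1}-a_j)\le\log m+C\log D$. Insert this in \eqref{sum} and use $m^{|\alpha|}/\alpha!\le e^{3m}$. We obtain
\begin{equation}\label{jensen}
\fint_B\log|W_k|^2\le r\fint_B\log|W_0|^2+Crm\log D.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We choose $h$.

By \cite{CC96} there is a smooth cutoff $\chi$, equal to $1$ on $B(x,\sqrt D)$ and supported in $B(x,2\sqrt D)$, with $|\Delta\chi|\le C/D$. The linear volume growth of Calabi and Yau gives $\int\chi\,d\mu\le C/\sqrt D$. For $0\le t\le1$ put
$$h^t(s)=\int|s|^2e^{tmD\chi}d\mu,$$
and take $h=h^1$. The curvature of each of these weights has bounded trace, so it has bounded determinant wherever it is positive. By the local holomorphic Morse inequalities \cite{Ber04}, the Bergman density of $h^t$, divided by $m^3$, is dominated and has upper limit at most $C$. The derivative of $\log\det h^t$ is the integral of $mD\chi$ against this density. So for large $m$,
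$$\log(\det h^1/\det h^0)\le Cm^4\sqrt D\le Crm\sqrt D.$$
Since $h^1\ge h^0$, the squared $h^1$-norm of $s_1\wedge\dots\wedge s_r$ is at most $\det h^1/\det h^0$. Also $\log|W_0|^2\le-mD+O(\log m)$ on $B$. Put $u=\frac1{rm}\log|W(s_1,\dots,s_r)|^2$. By Cauchy--Schwarz and \eqref{jensen},
$$\fint_Bu\le-D+C\sqrt D.$$

Apply this to the finitely many points $x$ of a $1$-net, and take $x$ within distance $1$ of a maximum point of $u$. Since $\Delta u\ge-C$, the weak Harnack inequality gives $\fint_B(\max u-u)\le C$. Hence $\max u\le-D/2$ for large $D$.
\end{proof}

\subsection{The product formula}

\begin{proof}[Proof of Theorem \ref{C}]
\noindent\textbf{Step 1.} We fix data depending only on $X$.

Let $K$ be a finitely generated field of definition for $X$, $\varpi$, a point of $X$, and divisors generating ${\rm Pic}(X)$. It is finite over some $\Q(t_1,\dots,t_d)$. Let $O$ be the integral closure of $\Z[t]$ in $K$, and $\mathcal X$ a normal projective model of $X$ over $O$. Choose $0\ne a\in\Z[t]$ such that, after inverting $a$, the ring $O$ is \'etale over $\Z[t]$, the model is smooth, and $\varpi$ generates its relative canonical bundle.

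Choose radii $\rho_j\ge1$ such that $a$ has no zero on the torus $|t_j|=\rho_j$. Let $\mathcal T\subset({\rm Spec}\,O)(\C)$ be its preimage, with the probability measure induced by Haar measure. The Mahler measure of a nonzero integer polynomial is at least $1$, so
\begin{equation}\label{prod}
\int_{\mathcal T}\log|f|\ge0\qquad(0\ne f\in O).
\end{equation}
Almost every $\sigma\in\mathcal T$ is an embedding $K\to\C$, and so extends to an automorphism of $\C$.

Extend divisors to $\mathcal X$ by closure, and call a section \emph{integral} if it is regular on $\mathcal X$. Wronskians of integral sections are regular where $a\ne0$. For each of the finitely many divisorial valuations $v$ of $\mathcal X$ over $a=0$, we have $v(\partial^\alpha f/\alpha!)\ge v(f)-C|\alpha|$ in fixed rational coordinates. So after dividing $\varpi$ by a fixed power of $a$, Wronskians of integral sections of any divisor are integral. By compactness, $\int|\varpi^\sigma|^2\ge\kappa>0$ on $\mathcal T$. Put $D=\max(D_0(\ep,\kappa),16)$.

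\smallskip
\noindent\textbf{Step 2.} We define a height for sections of $m\omega$.

We may regard $\omega$ as a $\Q$-divisor on $X$ defined over $K$. Then $X'$, which is the Proj of its section ring, is defined over $K$. Suppose that all conjugates of $(X',\omega)$ have diameter greater than $D$.

Fix a smooth reference metric on $\omega$ over the compact family $(X^\sigma)_{\sigma\in\mathcal T}$. For this metric, Cauchy's estimates give $\sup|W|\le e^{C_\omega rm}\prod\sup|s_j|$. The metrics of Lemma \ref{gain} on $X'^\sigma$ can be chosen continuously on an open subset of $\mathcal T$ of full measure. So there is a compact subset, with complement of measure at most $1/(2+C_\omega)$, on which that lemma applies for all $m$ beyond one bound. Use those metrics on this subset and the reference metric elsewhere. Put
$$h(s)=\int_{\mathcal T}\log\sup|s^\sigma|.$$
Then $h(ss')\le h(s)+h(s')$, and for large $m$,
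\begin{equation}\label{drop}
h(W(s_1,\dots,s_r))\le\sum h(s_j)-rm.
\end{equation}

On the other hand, nonzero integral sections of $m\omega$ satisfy $h(s)\ge-C'_\omega m$. Indeed, the first nonzero Taylor coefficient of $s$ at our fixed point has order $O(m)$. It has a denominator $a'^{O(m)}$ for a fixed $a'\in O$, and its absolute value at $\sigma$ is at most $e^{O(m)}\sup|s^\sigma|$. Apply \eqref{prod}.

\smallskip
\noindent\textbf{Step 3.} We use uniformity.

Let $\mathcal F_m^\lambda\subset H^0(X,m\omega)$ be the complex span of the integral sections with $h(s)\le\lambda m$. Take $\theta=\pi^*\omega-E$ on $Y$ as in the definition of $\ep$-uniformity, and put $\theta'=\theta+\ep K_Y/4$. Since $K_Y$ is effective and exceptional,
$$H^0(Y,m\theta)\subset H^0(Y,m\theta')\subset H^0(X,m\omega).$$
Call $\lambda$ \emph{admissible} if $H^0(m\theta)\subset\mathcal F_m^\lambda$ for all large divisible $m$. Some $\lambda$ is admissible, by finite generation. By Step 2, the admissible numbers are bounded below.

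Let $\lambda$ be admissible and fix a large $m$. The sections of $m\theta$ generate $\ep m$-jets everywhere on $Y$. So their Wronskians span a base point free subspace of $H^0(rm\theta')$. By multilinearity and \eqref{drop}, it lies in $\mathcal F_{rm}^{\lambda-1}$. The section ring of $rm\theta'$ is a finite module over the algebra generated by this subspace. Hence $\lambda-1/2$ is admissible as well, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{s:an}

Pass to a Gromov--Hausdorff limit $X_\infty=\mathcal R\sqcup\mathcal S$. We use the following facts \cite{CC96,CC00,CN15}. The regular set $\mathcal R$ is an open Ricci-flat K\"ahler manifold, with K\"ahler form $\omega$ and parallel volume form $\varpi$, and convergence is smooth there. The $\rho$-neighbourhood of $\mathcal S$ has volume at most $C\rho^3$. Any two points of $\mathcal R$ are joined by almost minimising paths in $\mathcal R$. By \cite[Theorem 1]{LS21}, holomorphic functions identify each tangent cone with a normal affine variety.

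The Sobolev, mean value, weak Harnack and Cheng--Yau inequalities hold with uniform constants, and we use them freely.

\subsection{Holomorphic functions}
We start with an observation. Let $s$ be a section of $T_X$ or $K_X$ on a domain of bounded size, with $\|\db s\|_{L^2}\le\delta^2$. Put $\rho=|s|^2+\delta^2$. These bundles have zero mean curvature, so commuting derivatives and using Cauchy--Schwarz gives
$$\Delta\log\rho\ge{\rm div}\,\Xi-C|\db s|^2/\rho,\qquad|\Xi|\le C|\db s|/\delta.$$
Solving a Dirichlet problem, we find
\begin{equation}\label{log}
\log(|s|^2+\delta^2)=v_0+v_1,\qquad v_0\text{ subharmonic},\quad\|v_1\|_{L^1}\le C\delta.
\end{equation}

For a map $F$ to $\C^3$, put $J=\partial F_1\wedge\partial F_2\wedge\partial F_3$. Given a base point $p$, let $U_a$ be the component of $\{|F|^2<a\}$ containing $p$.

\begin{lemma}\label{newton}
Fix $\kappa,R>0$. Consider a compact Ricci-flat K\"ahler threefold with $\Vol B(p,1)\ge\kappa$. Let $F\colon B(p,R+1)\to\C^3$ be harmonic, with $F(p)=0$, $|\nabla F|\le1/\kappa$, and $|F|^2\ge3$ on $\partial B(p,R)$. Suppose $|J|\ge\kappa$ on a subset of $U_{1/2}$ of volume at least $\kappa$. If $\varepsilon=\sup|\db F|$ is small enough, there is a holomorphic map on $U_1$ within $2\sqrt\varepsilon$ of $F$ in $C^1$.
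\end{lemma}

\begin{proof}
We improve $F$ repeatedly while shrinking the domain. Suppose $F$ is harmonic near $\overline{U_a}$, with $|\db F|\le\varepsilon$. Put $\ell=\log(1/\varepsilon)$.

\smallskip
\noindent\textbf{Step 1.} With $t'=(\log\ell)^{-1/7}$, we claim
\begin{equation}\label{jac}
\Vol\bigl(U_{a-t'}\cap\{|J|<\varepsilon^{1/50}\}\bigr)\le\ell^{-1/2}.
\end{equation}

The form $\beta=\db F$ satisfies $\nabla^*\nabla\beta=0$. So for compactly supported $f$,
\begin{equation}\label{kato}
\int|\nabla\beta|^2f^2\le C\varepsilon^2\int|\nabla f|^2.
\end{equation}
Thus \eqref{log} applies to $s=J$ on $U_{a-t'/4}$, with $\delta=\varepsilon^{1/3}$. The function $v_0$ is at most $C$ on $U_{a-t'/2}$, and at least $-C$ somewhere in $U_1$. Cover the connected set $U_{a-t'}$ by $Ct'^{-6}$ balls of radius $ct'$. The weak Harnack inequality along chains of these balls gives $\int_{U_{a-t'}}|v_0|\le\exp(Ct'^{-6})$. This proves \eqref{jac}.

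\smallskip
\noindent\textbf{Step 2.} Suppose that $t\ge1/\ell$ is small, and that $\{|J|<\varepsilon^{1/50}\}$ has volume at most $t^7$ in $U_a$. We construct a harmonic $F'$ on $U_{a-5t}$ with
\begin{equation}\label{step}
|\db F'|\le\varepsilon^{1+c},\qquad\|F'-F\|_{C^1}\le\sqrt\varepsilon.
\end{equation}

Put $\psi=|F|^2$, $k=\varepsilon^{-1/2}$ and $\tau=\varepsilon^{1/5}$. Use the weight $e^{-\Phi}$, where $\Phi=\chi(\psi)$ and $\chi$ is convex, with $\chi(x)=x$ for $x\le a-3t$, $\chi'=k$ for $x\ge a-2t$, and $\chi''\le Ck/t$. Then
$$i\partial\db\Phi\ge\chi'\sum i\partial F_l\wedge\overline{\partial F_l}-Ck|\nabla\beta|\omega,\qquad\Delta\Phi\le Ck/t.$$
Let $\alpha$ be a compactly supported $(0,q)$-form. Apply \eqref{kato} to $f=|\alpha|e^{-\Phi/2}$. It shows that the negative curvature term in the Bochner--Kodaira formula is at most
$$Ck\varepsilon\|\alpha\|\bigl(\|\nabla^{0,1}\alpha\|+\sqrt{k/t}\,\|\alpha\|\bigr)\le\tfrac12\|\nabla^{0,1}\alpha\|^2+\tau\|\alpha\|^2.$$
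Writing $\iota$ for contraction, we obtain
\begin{equation}\label{BK}
\tfrac12\|\nabla^{0,1}\alpha\|^2+\|\sqrt{\chi'}\,\iota_{\partial F}\alpha\|^2\le\|\db\alpha\|^2+\|\db^*\alpha\|^2+\tau\|\alpha\|^2.
\end{equation}

For each component of $\beta$, solve $(\Box+\tau)w=\beta$ on $U_a$ with Dirichlet conditions. Put $u=\db^*w$, $\sigma=\db w$ and $s=\tau w/\varepsilon$. Then
$$\beta-\db u=\db^*\sigma+\varepsilon s,\qquad\|u\|+\|\sigma\|\le C\varepsilon^{9/10},\qquad\|s\|\le C.$$
By \eqref{BK}, $\|\nabla^{0,1}s\|+\|\iota_{\partial F}s\|\le C\varepsilon^{1/10}$.

We first bound $\db^*\sigma$. We have $\db\sigma=0$ and $(\Box+\tau)\sigma=0$. Apply \eqref{BK} to $\sigma$ times a cutoff equal to $1$ on $U_{a-t}$. It gives $\|\iota_{\partial F}\sigma\|\le Ct^{-1}k^{-1/2}\|\sigma\|$ on the shell $a-2t\le\psi\le a-t$. Let $\vartheta(\psi)$ decrease from $1$ to $0$ across this shell. Integration by parts gives
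$$\|\vartheta\db^*\sigma\|\le2\|\iota_{\partial\vartheta}\sigma\|\le Ct^{-2}\varepsilon^{23/20}.$$

We next bound $s$ on $U_{a-3t}$, where the weight is bounded. View $s$ as a section of $T_X$, so that $\nabla^{0,1}$ is $\db$. Apply \eqref{log} with $\delta=\varepsilon^{1/30}$. Since $|J||s|\le C|\iota_{\partial F}s|$, the $L^2$ norm of $s$ is at most $\delta^2$ outside a set of volume $t^7$. Jensen's inequality on that set gives
$$\int\log(1+|s|^2/\delta^2)\le Ct^7\log(1/\delta).$$
The mean value inequality on balls of radius $ct$ then gives $v_0\le(2-Ct)\log\delta\le\log\delta$ on $U_{a-4t}$. So $|s|^2\le3\delta$ there, outside a set of volume $C\delta$. The Sobolev inequality gives $\|s\|_{L^3}\le C/t$. Hence $\|s\|_{L^2(U_{a-4t})}\le C\delta^{1/6}/t$.

We have shown $\|\db(F-u)\|_{L^2(U_{a-4t})}\le\varepsilon^{1+2c}$. Let $F'$ be the harmonic map with the boundary values of $F-u$. This replacement does not increase the $L^2$ norm of $\db$. Interior estimates now give \eqref{step}.

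\smallskip
\noindent\textbf{Step 3.} We iterate.

After Step 1, the hypothesis of Step 2 holds with $t=\ell^{-1/14}$. By \eqref{step} it persists with the same $t$. Perform Step 2 about $\ell^{1/28}$ times. Altogether $a$ decreases by at most $(\log\ell)^{-1/7}+C\ell^{-1/28}$, while $\ell$ increases to at least $\exp(c\ell^{1/28})$. Now return to Step 1. If the initial $\varepsilon$ is small, the total decrease from $a=2$ is less than $1/2$. The maps converge on $U_1$ to a holomorphic map.
\end{proof}

\subsection{Local potentials on the limit}

\begin{lemma}\label{pot}
Let $p\in X_\infty$.

(1) On $\mathcal R$ near $p$, we have $\omega=dd^c\varphi$ for a bounded function $\varphi$.

(2) A bounded pluriharmonic function on $\mathcal R$ near $p$ is, on a smaller neighbourhood, the real part of a bounded holomorphic function.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} Take $p_i\to p$. For every small $r$ and all large $i$, there are holomorphic maps $F_{r,i}\colon B(p_i,2r)\to\C^3$ with $J\not\equiv0$ and
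$$F_{r,i}(p_i)=0,\qquad|\nabla F_{r,i}|\le C/r,\qquad|F_{r,i}|\ge1\text{ outside }B(p_i,r/100),$$
where $C$ does not depend on $r$.

It suffices to check this along sequences of rescalings converging to a tangent cone. On the cone, choose a holomorphic map to $\C^3$ with an isolated zero at the vertex. After scaling the map and dilating the cone, we may assume that it has no other zero in some closed ball $\overline{B_R}$, that its norm is at least $2$ on $\partial B_R$, and that $B_3\subset U_{1/2}$. It is a limit of harmonic maps on the rescaled manifolds. Their $\db$ tends to zero in $L^2$, by smooth convergence on the regular set and the gradient bound. It then tends to zero uniformly, because its norm is subharmonic. Apply Lemma \ref{newton} and multiply by a constant.

Let $F_r$ denote a subsequential limit of $F_{r,i}$, for $r$ a negative power of $2$.

\smallskip
\noindent\textbf{Step 2.} We attach a normal germ to $p$.

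Fix $r$ and drop it from the notation. The map $F_i$ is proper over the unit ball, of bounded degree, which we may take to be a constant $d$. So a bounded holomorphic function on the preimage has a characteristic polynomial of degree $d$ with bounded holomorphic coefficients. These relations pass to the limit.

In particular $F_{r/2}$ takes finitely many values on $F^{-1}(0)$. It therefore vanishes on the connected component of $p$ in $F^{-1}(0)$. By induction, that component lies in $B(p,2^{-j}r)$ for every $j$, so it is $\{p\}$.

The norms of the functions $J_i/\varpi_i$ converge to a holomorphic function $\delta$ on the ball. It is not identically zero, because the sum of $|J_i|^{-2}$ over a fibre has bounded integral. Over $\{\delta\ne0\}$ the maps $F_i$ are locally uniformly bi-Lipschitz. So $F$ is there a $d$-sheeted covering by an open subset of $\mathcal R$. This subset is dense in $\{|F|<1\}$, by local connectedness of $\mathcal R$. It follows that $F^{-1}(0)$ has at most $d$ components, so $p$ is isolated in it.

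Choose a neighbourhood $V$ of $p$, proper over a small ball, with $V\cap F^{-1}(0)=\{p\}$. By Grauert--Remmert, its covering part extends to a finite normal cover $Z$ of that ball. By local connectedness, $Z$ has one point $z$ over $0$. There is a holomorphic map $V\cap\mathcal R\to Z$, and it is a proper modification over the complement of $F(\mathcal S)$. Since $F$ is Lipschitz, $F(\mathcal S)$ has Hausdorff dimension at most $3$. So $\varpi$ has no zero or pole along any divisor of $Z$. As it is also square integrable, $Z$ has canonical, hence rational, singularities.

Let $\tilde Z\to Z$ be a resolution. Near the fibre over $z$ we have $H^1(\tilde Z,\R)=0$. Bounded pluriharmonic functions extend across analytic sets. This proves (2).

\smallskip
\noindent\textbf{Step 3.} We prove (1).

The pushforward $F_*(\omega|_V)$ has finite mass. So it extends by zero across $\{\delta=0\}$ to a closed positive current $dd^c\Psi$. The pullback of this current to $\tilde Z$ dominates $\omega$. So it equals $\Theta+\Theta'$, where $\Theta$ is the extension of $\omega$ by zero, and both summands are closed and positive.

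For small $\rho$, the map $F_\rho$ is holomorphic near $z$, and $|F_\rho|=O(|F|^{1/d})$. Demailly's comparison theorem for Lelong numbers \cite[Chapter III, \S7]{Dem} gives
$$\nu(\Psi,0)=\nu(\Theta,\log|F|)\le d^2\nu(\Theta,\log|F_\rho|)\le C\int_{|F_\rho|<1}\omega\wedge(dd^c|F_\rho|^2)^2\le C\rho^2.$$
Thus $\nu(\Psi,0)=0$. By \cite{Fav99}, the pullback of $\Psi$ has zero Lelong numbers on the fibre over $z$, and hence so do $\Theta$ and $\Theta'$. By regularisation \cite{Dem92}, both have non-negative degree on every curve in this fibre. The two degrees add up to zero, so they vanish.

For a rational singularity, a real cohomology class of degree two that vanishes on these curves is zero near the fibre \cite[(12.1.4)]{KM92}. Since also $H^1(\OO_{\tilde Z})=0$, we get $\Theta=dd^c\varphi$ after shrinking. Every prime divisor of $V\cap\mathcal R$ appears on $\tilde Z$, because $\varpi$ does not vanish along it. So $dd^c\varphi=\omega$ on all of $V\cap\mathcal R$.

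Finally, $\varphi$ lies in $L^q(|\varpi|^2)$ for all $q<\infty$ and has constant Laplacian. There are cutoffs around $\mathcal S$ whose gradients tend to zero in $L^{5/2}$. So Moser iteration applies, and $\varphi$ is locally bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{pot} and local connectedness of $\mathcal R$, a sufficiently fine finite cover of $X_\infty$ by balls $V_a$ carries the following data on regular parts. There are bounded functions $\varphi_a$ and $u_{ab}$, and constants $c_{abe}$, with
$$dd^c\varphi_a=\omega,\qquad d^c(\varphi_a-\varphi_b)=du_{ab},\qquad u_{ab}+u_{be}+u_{ea}=c_{abe}.$$
By the cutoffs just used, these functions have locally square integrable gradients. The constants form a real $2$-cocycle $c$ on the nerve of the cover.

Take a subordinate Lipschitz partition of unity $\rho_a$, built from distance functions, and put $\gamma_c=\sum c_{abe}\rho_e\,d\rho_a\wedge d\rho_b$. On $\mathcal R$,
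$$\omega-\gamma_c=d\Bigl(\sum\rho_a\,d^c\varphi_a+\sum u_{ab}\rho_b\,d\rho_a\Bigr).$$
The primitive is in $L^2$. Stokes' theorem with cutoffs gives $\int\gamma_c\wedge\omega^2=\int\omega^3>0$. The nerve is a finite complex, so $c$ is a real combination of integral cocycles. Hence some integral cocycle $c'$ has $\int\gamma_{c'}\wedge\omega^2\ne0$.

The same formulas for $\rho_a$ define uniformly Lipschitz maps from $X_i$ to the nerve. Let $M_i\in H^2(X_i,\Z)$ be the pullback of $c'$. It is represented by a uniformly bounded closed form, so the numbers $M_i^j\cdot\omega_i^{3-j}$ are bounded. These forms converge weakly to $\gamma_{c'}$ on $\mathcal R$. So $M_i\cdot\omega_i^2$ has a nonzero limit.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{A}, it suffices to show that a strict Calabi--Yau threefold $X$ has short classes. Suppose not. Then there are classes of volume $1$ for which the least norm of a nonzero integral class tends to infinity. The same holds for their positive parts $P_i$. Each $P_i$ is nef on a minimal model $X_i$. Choose an ample $\Q$-divisor $\omega_i$ on $X_i$ with $P_i\le\omega_i\le1.1P_i$. The sequence $(X_i,\omega_i)$ is sparse.

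By Theorems \ref{B} and \ref{C}, after passing to a subsequence and to conjugates, the Ricci-flat metrics have bounded diameter. Conjugation preserves sparseness. Since $H^2(\OO_{X_i})=0$, Theorem \ref{D} gives divisors $M_i\not\equiv0$ with $M_i^j\cdot\omega_i^{3-j}$ bounded.

Drop the index, keep the notation of Section \ref{s:alg}, and put $M'=M/\|M\|_\omega$. Then $M'^j\cdot\omega^{3-j}\to0$ for $j\ge1$. After a change of sign, $\beta=\omega+M'$ satisfies $0\le\beta\le2\omega$ and is not big. Apply Lemma \ref{diff}(2), with $I=\OO_X$, to the big classes $\omega+tM'$ with $t<1$. By Lemma \ref{van}(2), letting $t\to1$,
$$\vol(\beta+2A\eta\omega)\ge(\beta+2A\eta\omega)^3\ge1/2.$$
But on classes $\le3\omega$, the derivative of the volume in the direction $\omega$ is at most $27\omega^3$ \cite{BFJ09}. Since $\vol(\beta)=0$, the left side is at most $C\eta$. This contradicts $\eta\to0$.
\end{proof}

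\begin{proof}[Proof of Corollary \ref{cor}]
Threefolds of negative Kodaira dimension have no minimal models, and the case of positive Kodaira dimension is proved in \cite{Kaw97}. In Kodaira dimension zero, a minimal model $X$ has $K_X\equiv0$ by abundance, and all other minimal models are SQMs of $X$. Chambers in one orbit of ${\rm PsAut}(X)$ correspond to isomorphic varieties. So Theorem \ref{main} gives the result.
\end{proof}

\end{document}
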